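\documentclass[10pt,english]{smfart}
\usepackage{amssymb,amsfonts,amsmath,smfthm,mathrsfs}
\let\mathcal\mathscr
\def\Pic{\mathop{\rm Pic}\nolimits}
\def\NS{\mathop{\rm NS}\nolimits}
\def\Aut{\mathop{\rm Aut}\nolimits}
\def\Der{\mathop{\rm Der}\nolimits}
\def\gr{\mathop{\rm gr}\nolimits}
\def\ch{\mathop{\rm ch}\nolimits}
\def\Z{{\bf Z}}\def\Q{{\bf Q}}\def\R{{\bf R}}\def\C{{\bf C}}\def\P{{\bf P}}\def\F{{\bf F}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}\def\cN{{\mathcal N}}\def\cO{{\mathcal O}}\def\cR{{\mathcal R}}
\def\cEnd{\mathop{\mathcal E\!\mathit{nd}}\nolimits}
\def\cHom{\mathop{\mathcal H\!\mathit{om}}\nolimits}

\title{Coverings of small degree of simple abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\alttitle{Rev\^etements de petit degr\'e des vari\'et\'es ab\'eliennes simples}

\begin{document}
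\frontmatter
\begin{abstract}
Let $f:Y\to X$ be a covering of degree $d$ of a simple abelian variety of dimension $n$ by a smooth variety, with no intermediate isogeny. Debarre proved that the associated vector bundle $E_f$ is ample. We describe $f$ when $n\ge d(1+\log_2d)^2$: the bundle $E_f$ is a direct sum of semihomogeneous bundles, $f$ becomes an iterated complete intersection after an isogeny, and $X$ and $Y$ have the same rational cohomology in all degrees $<n$. We also show that $\Pic(X)\simeq\Pic(Y)$ as soon as $d\le n-1$, as Debarre expected.
\end{abstract}

\begin{altabstract}
Soit $f:Y\to X$ un rev\^etement de degr\'e $d$ d'une vari\'et\'e ab\'elienne simple de dimension $n$ par une vari\'et\'e lisse, sans isog\'enie interm\'ediaire. Si $n\ge d(1+\log_2d)^2$, le fibr\'e $E_f$ est somme directe de fibr\'es semi-homog\`enes, $f$ devient une intersection compl\`ete it\'er\'ee apr\`es isog\'enie, et $X$ et $Y$ ont m\^eme cohomologie rationnelle en degr\'es $<n$. De plus, $\Pic(X)\simeq\Pic(Y)$ d\`es que $d\le n-1$.
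\end{altabstract}

\maketitle

\mainmatter
\section{Introduction}

All varieties are complex. By a {\em covering}, we mean a finite surjective morphism $f:Y\to X$ of degree $d\ge2$ between smooth connected projective varieties, whose dimension we denote by $n$. The trace gives a decomposition
$$f_*\cO_Y=\cO_X\oplus E_f^*,$$
and $Y$ embeds with codimension $d-1$ in the total space of $E_f$. Coverings of small degree should therefore behave like subvarieties of small codimension. Indeed, when $E_f$ is ample, Lazarsfeld proved the analog of Barth's theorem: $H^i(f,\C)$ is bijective for $i\le n-d+1$ (\cite{la}; \cite{laz}, Theorem 7.1.16). Ampleness holds when $X$ is a projective space (\cite{la}) or any rational homogeneous space with Picard number one (\cite{df}). Debarre established it when $X$ is a simple abelian variety and $f$ factors through no nontrivial isogeny (\cite{de2}).

For subvarieties of projective space, the expected reason behind Barth's theorem is that they are complete intersections. We prove a statement of this kind for coverings of simple abelian varieties.

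Say that $f$ is an {\em iterated complete intersection} of codimension $e$ if it factors as
$$Y=V_{2e}\to V_{2e-1}\to\dots\to V_0=X,$$
where, for some ample line bundles $L_1,\dots,L_e,M_1,\dots,M_e$ on $X$,
\begin{itemize}
\item $e$ of the arrows are torsors under the pull-backs of $L_1,\dots,L_e$;
\item the other $e$ are inclusions of Cartier divisors, defined by sections of the pull-backs of $M_1,\dots,M_e$.
\end{itemize}
In other words, one adjoins $e$ variables and imposes $e$ equations, one at a time. Towers of cyclic coverings with ample branch divisors pulled back from $X$ are typical examples, as are coverings cut out by $e$ such equations in the total space of $L_1\oplus\dots\oplus L_e$.

\begin{theo}\label{intro}
Let $X$ be a {\em simple} abelian variety of dimension $n$ and let $f:Y\to X$ be a covering of degree $d$ which factors through no nontrivial isogeny. Assume $n\ge d(1+\log_2d)^2$.

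{\rm a)} The bundle $E_f$ is a direct sum of semihomogeneous vector bundles.

{\rm b)} The pull-back of $f$ by some isogeny $X'\to X$ is an iterated complete intersection of codimension at most $\log_2d$.

{\rm c)} The map $H^i(f,\Q):H^i(X,\Q)\to H^i(Y,\Q)$ is bijective for all $i<n$.
\end{theo}

Theorem \ref{main} gives a more precise bound. The hypothesis on $n$ is optimal up to the logarithmic factor, since c) can fail for $n=d-1$. This and other complements are in the final remarks.

For smooth subvarieties of projective space, Hartshorne showed that a degree small with respect to the dimension forces a complete intersection (\cite{ha}, Theorem 3.3), and the sharp bound was recently found by Fedorov (\cite{fe}). For coverings, the closest result I know is Fujita's: a triple covering of $\P^n$, with $n\ge4$, embeds in a line bundle (\cite{fu}).

We also answer a question left open in \cite{de2}, where the Picard groups of $X$ and $Y$ are compared only up to finite index.

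\begin{theo}\label{pic}
Let $f:Y\to X$ be a covering of degree $d$ such that $E_f$ is ample, for example a covering of a simple abelian variety which factors through no nontrivial isogeny. Then $H^i(f,\Z)$ is bijective for $i\le n-d+1$. If $d\le n-1$, so is $\Pic(f):\Pic(X)\to\Pic(Y)$.
\end{theo}

For $X=\P^n$, this is due to Lazarsfeld (\cite{la2}, \S~3).

The proof of Theorem \ref{intro} starts from the locus $Z\subset X$ over which the fiber of $f$ is most degenerate. Its codimension is at most $d\log_2d$. The connected automorphism group of a fiber is solvable (\cite{sc}), so that $f_*\cO_Y$ is filtered by line bundles on an \'etale cover of $Z$. We show that the classes of these line bundles come from $X$, up to isogeny (\S~\ref{s3}), and that a suitably reordered filtration extends to $X$ (\S~\ref{s4}). Variables and equations are then read off from the associated graded algebra (\S~\ref{s5}). When $X$ carries a line bundle of index $1$, and only then, we also use Ma's recent proof of Halperin's conjecture (\cite{ma}).

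\section{Integral cohomology}\label{s2}

Recall the following consequence of Artin's vanishing theorem (\cite{bbd}, \S~4.1). If a variety $W$ is locally defined, as a set, by $r$ equations in a smooth variety of dimension $N$, local systems on $W$ (over any field) lie in ${}^pD^{\ge N-r}$. If $W$ is moreover affine, they have no compactly supported cohomology in degrees $<N-r$.

\begin{proof}[Proof of Theorem \ref{pic}]
Fix a prime $p$ and set $\cR=f_*\F_p$ and $\cK=\cR/\F_p$. We will show
\begin{equation}\label{K}
H^i(X,\cK)=0\qquad\text{for }i\le n-d+1.
\end{equation}
The sheaf $f_*\Z/\Z$ has free stalks and finitely generated cohomology, so it then has no cohomology in this range either, and the first assertion follows. The second is a consequence of the first, by Hodge theory and the exponential sequence.

For $k\ge2$, the $k$-fold fiber product $Y^k$ of $Y$ over $X$ is a local complete intersection of dimension $n$. Since $Y$ embeds in $E_f$, the open subset $U_k=\{y_1\ne y_2\}$ of $Y^k$ is the nonvanishing locus of a section of the pull-back $E$ of $E_f$, which is ample. Following Sommese (\cite{so}), consider the corresponding section of $\cO_{\P(E)}(1)$. Its nonvanishing locus is an affine local complete intersection of dimension $n+d-2$, and a bundle of affine spaces of dimension $d-2$ over $U_k$. Therefore,
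\begin{equation}\label{U}
H^i_c(U_k,\F_p)=0\qquad\text{for }i\le n-d+1.
\end{equation}

The multiplication $\cR\otimes\cR\to\cR$ is split, with kernel isomorphic to $\cR\otimes\cK$. It follows that the group in (\ref{U}) is $H^i(X,\cR\otimes\cK\otimes\cR^{\otimes(k-2)})$, and that it contains $H^i(X,\cR\otimes\cK^{\otimes(k-1)})$ as a direct summand. The exact sequences
$$0\to\cK^{\otimes j}\to\cR\otimes\cK^{\otimes j}\to\cK^{\otimes(j+1)}\to0$$
now give $H^i(X,\cK)\simeq H^{i-1}(X,\cK^{\otimes2})\simeq\dots\simeq H^{-1}(X,\cK^{\otimes(i+2)})=0$ for $i\le n-d+1$. This is (\ref{K}).
\end{proof}

\section{Subvarieties of small codimension}\label{s3}

From now on, $X$ is a simple abelian variety of dimension $n$. Any curve in $X$ generates $X$, and two subvarieties whose dimensions add up to at least $n$ meet (\cite{de1}; see also \cite{dm}).

We will use two theorems of Kr\"amer and Weissauer on a complex perverse sheaf $P$ on $X$ (\cite{kw}, Theorem 1.1 and Proposition 10.1): for a general local system $\chi$ of rank one, $H^i(X,P\otimes\chi)$ vanishes for $i\ne0$; and if the Euler characteristic of $P$ is zero, $P$ is a shifted local system. By the K\"unneth formula, they imply that the convolution of two perverse sheaves has only shifted local systems as perverse cohomology sheaves in nonzero degrees.

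The following Barth-type statement allows singularities. The use of the difference map comes from \cite{de1}; convolution is applied to related questions in \cite{dm}.

\begin{prop}\label{barth}
Let $Z$ be a connected finite \'etale cover of a closed subset of $X$ locally defined by $r$ equations, with $2r<n$. Assume that the map $g:Z\to X$ is surjective on fundamental groups. Then $H^i(g,\Q)$ is bijective for $i<n-2r$ and injective for $i=n-2r$.
\end{prop}

\begin{proof}
Let $\chi$ be a local system of rank one on $X$ and define $\delta:Z\times Z\to X$ by $\delta(z,z')=g(z)-g(z')$. The complex $R\delta_*(g^*\chi\boxtimes\C)$ is the convolution of two objects of ${}^pD^{\ge n-r}$. Its perverse cohomology sheaves in degrees $<2n-2r$ are therefore shifted local systems. Since ${}^pD^{\ge2n-2r}\subset D^{\ge n-2r}$, its ordinary cohomology sheaves are locally constant in degrees $<n-2r$.

Let $\widetilde X\simeq\C^n$ be the universal cover of $X$ and let $W\to\widetilde X$ be the pull-back of $\delta$. The first projection $p:W\to Z$ is a locally trivial fibration whose fiber $\widetilde Z=Z\times_X\widetilde X$ is connected. By the Leray spectral sequence of the proper map $W\to\widetilde X$, the restriction
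\begin{equation}\label{res}
H^i(W,p^*g^*\chi)\to H^i(\delta^{-1}(0),p^*g^*\chi)
\end{equation}
is bijective for $i<n-2r$. In particular, $\delta^{-1}(0)$ is connected. As $g$ is unramified, the diagonal is open and closed in $\delta^{-1}(0)$, hence equal to it. Thus (\ref{res}) is the restriction to a section of $p$.

Suppose that $H^j(\widetilde Z,\C)\ne0$ for some $j$ with $0<j<n-2r$, and take $j$ minimal. Since $p$ has a section, we have
$$H^j(W,p^*g^*\chi)\simeq H^j(Z,g^*\chi)\oplus\bigl(H^j(\widetilde Z,\C)\otimes\chi\bigr)^{\pi_1(X)},$$
and the second summand vanishes for every $\chi$, by (\ref{res}). But $H_j(\widetilde Z,\C)$ is a nonzero module of finite type over the Laurent polynomial ring $\C[\pi_1(X)]$, so it has a quotient of dimension one. This is a contradiction. The Cartan--Leray spectral sequence of $\widetilde Z\to Z$ now gives the result.
\end{proof}

\section{Extending filtrations}\label{s4}

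We view the elements of $\NS(X)$ as Hermitian forms. Since $X$ is simple, a nonzero class is nondegenerate; its {\em index} is its number of negative eigenvalues.

A vector bundle on $X$ is {\em pure of class} $\alpha\in\NS(X)$ if it is a successive extension of line bundles of class $\alpha$. It is {\em semihomogeneous} if it becomes pure after an isogeny. We need the following standard facts (see \cite{muk}):

a) a morphism between pure bundles of the same class has constant rank, and its kernel and cokernel are pure of that class;

b) tensor products of pure bundles are pure;

c) a pure bundle of class $\alpha\ne0$ has cohomology only in degree the index of $\alpha$.

\smallskip
In this section, $\phi:S\to X$ is a finite morphism from a normal projective variety of dimension $m\ge\frac n2+2$, and $\widetilde S\to S$ is a desingularization. We say that a class is {\em $S$-positive} if it has at least $n-m+2$ positive eigenvalues. If $\alpha\ne0$, either $\alpha$ or $-\alpha$ is $S$-positive. An $S$-positive class need not be nef on $S$, but Mumford's proof of the Ramanujam vanishing theorem through Bogomolov instability (see \cite{re}) still works.

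\begin{lemm}\label{van}
Let $D$ be a line bundle on $S$ whose class in $H^2(S,\Q)$ is $\phi^*\alpha$, with $\alpha$ $S$-positive. Then $D\cdot h^{m-1}>0$ for some ample class $h$ on $S$, and
$$H^0(S,D^{-1})=H^1(S,D^{-1})=H^0(\widetilde S,\Omega^1_{\widetilde S}\otimes D^{-1})=0.$$
\end{lemm}

\begin{proof}
A polarization identifies $\NS(X)_\R$ with the space of symmetric real endomorphisms of $X$, which is stable under taking polynomials. For any $\varepsilon>0$, there is therefore a real ample class $H$ with respect to which the eigenvalues of $\alpha$ are $1$ and $-\varepsilon$. On a linear subspace of dimension $m-1$ (resp.\ $m$), the eigenvalues of $\alpha$ lie in $[-\varepsilon,1]$ and at least one (resp.\ two) of them equal $1$. For $\varepsilon$ small, their sum is positive in both cases, and so is their second elementary symmetric function in the second case. This remains true for a nearby rational $H$. Setting $h=\phi^*H$ and integrating, we get
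\begin{equation}\label{pos}
D\cdot h^{m-1}>0,\qquad D^2\cdot h^{m-2}>0,\qquad D\cdot\Delta\cdot h^{m-2}>0
\end{equation}
for every nonzero effective Weil divisor $\Delta$ on $S$. In particular, $H^0(S,D^{-1})=0$.

Let $\Sigma\subset\widetilde S$ be the inverse image of a general complete intersection surface cut out by a large multiple of $h$. It is smooth, and $D\vert_\Sigma$ is big by (\ref{pos}). A nonzero map $D\to\Omega^1_{\widetilde S}$ would induce a nonzero map $D\vert_\Sigma\to\Omega^1_\Sigma$, which Bogomolov's lemma forbids (\cite{bo}).

Consider finally an extension $0\to\cO_S\to F\to D\to0$. On $\Sigma$, we have $c_1(F)^2-4c_2(F)=D^2>0$. By the theorems of Bogomolov and Flenner (\cite{hl}, Theorems 7.3.3 and 7.1.1), $F$ is not $h$-semistable on $S$. A saturated destabilizing subsheaf has positive degree, hence maps isomorphically onto $D(-\Delta)$ for some effective Weil divisor $\Delta$. It induces a saturated subsheaf $D(-\Delta')$ of $F\vert_\Sigma$, where $\Delta'$ is the trace of $\Delta$ up to exceptional curves. We have $(D-2\Delta')\cdot h>0$, and $(D-\Delta')\cdot\Delta'\le c_2(F\vert_\Sigma)=0$, so that $(D-2\Delta')^2\ge D^2$. The Hodge index theorem gives $D\cdot(D-2\Delta')\ge D^2$, that is, $D\cdot\Delta'\le0$. By (\ref{pos}), $\Delta=0$ and the extension splits.
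\end{proof}

The next result is a criterion of Horrocks type; see \cite{hal} for other criteria by restriction to subvarieties. Its proof uses translations, and a descent argument in the style of Grauert and M\"ulich.

\begin{prop}\label{ext}
Let $\cF$ be a vector bundle on $X$ and let $\alpha_1,\dots,\alpha_s$ be classes such that $\alpha_i-\alpha_j$ is $S$-positive for $i<j$. Let $0=F_0\subset\dots\subset F_s=\phi^*\cF$ be a filtration such that $F_i/F_{i-1}$ is a successive extension of $r_i$ line bundles of class $\phi^*\alpha_i$. Assume $\ch_2(\cF)=\frac12\sum r_i\alpha_i^2$ in $H^4(X,\Q)$. Then $F_\bullet$ is the pull-back of a filtration of $\cF$ whose quotients are pure of classes $\alpha_1,\dots,\alpha_s$.
\end{prop}

\begin{proof}
Define $\sigma:S\times X\to X$ by $\sigma(z,a)=\phi(z)+a$. Consider the $X$-scheme whose fiber over $a$ parametrizes flags of subbundles of $\sigma^*\cF\vert_{S\times\{a\}}$ with the same ranks as $F_\bullet$. At a point $u$, its relative tangent and obstruction spaces are $H^0(S,\cN_u)$ and $H^1(S,\cN_u)$, where $\cN_u$ is the bundle of endomorphisms modulo those preserving the flag. At the point $F_\bullet$, this bundle is a successive extension of line bundles of classes $\phi^*(\alpha_j-\alpha_i)$, with $i<j$. By Lemma \ref{van}, our scheme is \'etale over $X$ at this point.

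For $i<j$, choose an ample class $h_{ij}$ on $S$ for which $\phi^*(\alpha_i-\alpha_j)$ has positive degree. Fix also a smooth curve $C\subset S$. There is a connected open neighborhood $U$ of $F_\bullet$, \'etale over $X$, such that for all $u\in U$,
\begin{itemize}
\item[(i)] $H^0(\widetilde S,\Omega^1_{\widetilde S}\otimes\cN_u)=0$;
\item[(ii)] the quotients $G_i(u)$ of the flag are slope semistable for all the chosen ample classes, and semistable on $C$.
\end{itemize}
By (ii), there is no nonzero map $G_i(u)\to G_j(u')$ for $i<j$ and $u,u'\in U$. Two points of $U$ over the same point of $X$ are therefore equal, and $U$ is an open neighborhood of $0$ in $X$.

The universal flag lifts $\sigma:\widetilde S\times U\to X$ to a morphism to the flag bundle of $\cF$. The differential of this lift along the fibers of $\sigma$ restricts on $\widetilde S\times\{u\}$ to a section of $\Omega^1_{\widetilde S}\otimes\cN_u$, hence vanishes by (i). Now $\sigma$ is smooth, and its fibers are open in $\widetilde S$, hence connected. The flag therefore descends to a filtration of $\cF$ by subbundles over the open set $X^0=\phi(S)+U$, whose pull-back to $S$ is $F_\bullet$. The complement of $X^0$ misses $\phi(S)$, so its codimension is greater than $m$, hence at least $3$.

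Let $\cG_i$ be the reflexive extension to $X$ of the $i$th quotient. The class $c_1(\cG_i)-r_i\alpha_i$ vanishes on $S$. By Lemma \ref{van}, neither this class nor its opposite is $S$-positive, so it is zero.

Since $\phi(C)$ generates $X$, its class in $\bigwedge^2H_1(X,\Q)$ is positive definite. Its inverse is a rational polarization $H$, and $H^{n-1}$ is proportional to the class of $\phi(C)$. By (ii), $\cG_i$ is semistable on general translates of $C$, hence $H$-semistable. Bogomolov's inequality reads
$$\bigl(\ch_2(\cG_i)-\tfrac12r_i\alpha_i^2\bigr)\cdot H^{n-2}\le0.$$
By hypothesis, these numbers add up to zero, so they all vanish. By \cite{si}, Theorem 2, a semistable reflexive sheaf with $c_1=0$ and $\ch_2\cdot H^{n-2}=0$ is a successive extension of stable bundles with vanishing Chern classes. These come from irreducible unitary representations of the abelian group $\pi_1(X)$, hence have rank one. It follows that $\cG_i$ is pure of class $\alpha_i$.

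Finally, $H^0$ and $H^1$ of a vector bundle are the same on $X$ and on $X^0$. The successive extensions which make up $\cF\vert_{X^0}$ thus extend to $X$, and the resulting bundle is $\cF$.
\end{proof}

\section{The main theorem}\label{s5}

Let $A=\C[[x_1,\dots,x_e]]/(F_1,\dots,F_e)$ be a complete intersection of length $d$ and embedding dimension $e$, with maximal ideal $\mathfrak m$. The $F_j$ have order at least $2$, so $d\ge2^e$. A derivation is determined by the images of the $x_i$, which lie in $\mathfrak m$, so $\dim\Aut(A)\le e(d-1)$. A torus in $\Aut(A)$ acts faithfully on $\mathfrak m/\mathfrak m^2$, so has dimension at most $e$. Deformations of $A$ are unobstructed, and the exact sequence
$$0\to\Der(A)\to A^e\xrightarrow{(\partial F_j/\partial x_i)}A^e\to T^1(A)\to0$$
shows that their tangent space $T^1(A)$ has the same dimension as $\Aut(A)$. We will also use two deeper facts:
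\begin{itemize}
\item the identity component of $\Aut(A)$ is solvable (\cite{sc}, Corollary 2; the homogeneous case is due to Kraft and Procesi);
\item if the $F_j$ are homogeneous for positive integral weights on the $x_i$, then $A$ has no nonzero derivation of negative degree (\cite{ma}).
\end{itemize}

\begin{theo}\label{main}
Let $X$ be a {\em simple} abelian variety of dimension $n$ and Picard number $\rho$, and let $f:Y\to X$ be a covering of degree $d$ which factors through no nontrivial isogeny. Let $e$ be the maximal corank of the differential of $f$, and assume
$$n\ge\bigl(1+\min(e,\rho)\bigr)\,ed+2.$$
After pull-back by an isogeny, $E_f$ is a direct sum of pure bundles and $f$ is an iterated complete intersection of codimension $e$.
\end{theo}

\begin{proof}
Set $\cA=f_*\cO_Y$ and write $\cA(x)$ for its fiber at $x$. The map $\pi_1(f)$ is surjective, so the hypotheses are preserved under pull-back by isogenies. The bundle $E_f$ is ample by \cite{de2}.

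\medskip\noindent{\em Step 1: the most degenerate fiber.}
The ample bundle $f^*E_f$ has rank $d-1\le n$, so its tautological section vanishes at some point $y$. All elements of the maximal ideal of $y$ in $\cA(f(y))$ then have trace zero. This ideal contains no nonzero idempotent, hence $\cA(f(y))$ is local.

Among the fibers of $\cA$ that are local, choose one, say $A$, for which $r=\dim\Aut(A)$ is maximal. It is a complete intersection of embedding dimension at most $e$. Thus $r+1\le ed$, and
\begin{equation}\label{ineq}
n\ge2r+4,\qquad n>\bigl(1+\min(e,\rho)\bigr)(r+1).
\end{equation}

Let $Z$ be the set of points $x$ such that $\cA(x)\simeq A$. A local frame of $\cA$ defines a morphism to the scheme $\cB$ of commutative algebra structures on $\C^d$, and $Z$ is the inverse image of the ${\rm GL}_d$-orbit $O$ of $A$. The boundary of $O$ consists of local algebras with larger automorphism groups, so $Z$ is closed. Along $O$, the scheme $\cB$ is smooth and $O$ has codimension $\dim T^1(A)=r$. Hence $Z$ is locally defined by $r$ equations.

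On a connected finite \'etale cover $Z'$ of $Z$, the pull-back of $\cA$ is associated with a principal bundle under the connected solvable group $B=\Aut(A)^0$. Since $Z'$ contains a curve, the image of $\pi_1(Z')$ has finite index in $\pi_1(X)$. After an isogeny, we may assume that this index is $1$, and Proposition \ref{barth} applies.

Each character $\chi$ of $B$ defines a line bundle $L_\chi$ on $Z'$. The map $H^2(X,\Q)\to H^2(Z',\Q)$ is an isomorphism of mixed Hodge structures, so $c_1(L_\chi)$ comes from a unique class in $\NS(X)_\Q$, which we denote by $-\nu(\chi)$. After pulling everything back by a multiplication map of $X$, we may assume that the image $\Lambda$ of the homomorphism $\nu$ lies in $\NS(X)$. Its rank is at most $\min(e,\rho)$.

Choose a maximal torus $T$ of $B$. It has the same characters as $B$, so $\nu$ defines a grading $A=\bigoplus_{\alpha\in\Lambda}A_\alpha$. Call $\alpha$ a {\em weight} if $A_\alpha\ne0$. On $Z'$, the bundle $\cA$ is a successive extension of line bundles, $\dim A_\alpha$ of which have class $-\alpha$. Since $H^4(X,\Q)$ injects into $H^4(Z',\Q)$, we obtain
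\begin{equation}\label{ch}
\ch_2(\cA)=\tfrac12\sum_\alpha(\dim A_\alpha)\,\alpha^2.
\end{equation}
Let $\phi:S\to X$ be the normalization of a component of $Z'$. Its dimension is at least $n-r\ge\frac n2+2$.

\medskip\noindent{\em Step 2: ordering the weights.}
Let $\Phi$ be the finite set of nonzero classes $\pm(\alpha+\beta-\gamma)$, where $\alpha$, $\beta$, and $\gamma$ are weights. It contains all nonzero differences of weights. Let $\Phi_+$ be the set of its elements of index at most $r+1$.

By (\ref{ineq}), any $1+\min(e,\rho)$ elements of $\Phi_+$ are simultaneously positive on some vector. By Carath\'eodory's theorem, $0$ is not in the convex hull of $\Phi_+$. There is therefore a homomorphism $\lambda:\Lambda\to\R$ which is positive on $\Phi_+$, and we may take it injective. We order $\Lambda$ by means of $\lambda$. If $\delta\in\Phi$ and $\delta>0$, then $-\delta\notin\Phi_+$, so $\delta$ has at least $r+2$ positive eigenvalues. Hence {\em positive elements of $\Phi$ are $S$-positive.}

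\medskip\noindent{\em Step 3: a filtration of the algebra $\cA$.}
Let $P\subset B$ be the stabilizer of the filtration of $A$ by the subspaces $A_{\le\alpha}=\bigoplus_{\beta\le\alpha}A_\beta$. It contains $T$, hence is connected. We claim that our principal $B$-bundle reduces to $P$ on $S$.

Filter the unipotent radical of $B$ by normal subgroups $N_i$ of $B$, such that $N_i/N_{i+1}$ is a line on which $B$ acts by a character $\chi_i$. The class $\nu(\chi_i)$ is a difference of weights. If $\nu(\chi_i)\le0$, we have $PN_i=PN_{i+1}$. Otherwise, $PN_i/PN_{i+1}$ is an affine line, and reductions from $PN_i$ to $PN_{i+1}$ are the sections of a torsor under $L_{\chi_i}$. Such sections exist, since $H^1(S,L_{\chi_i})=0$ by Lemma \ref{van}. This proves the claim.

The reduction gives a filtration of $\phi^*\cA$ to which Proposition \ref{ext} applies, by (\ref{ch}) and Step 2. We obtain an increasing filtration of $\cA$ by subbundles $\cA_{\le\alpha}$, whose quotients $\cG_\alpha$ are pure of class $-\alpha$.

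If there is a nonzero map $\cG_\alpha\otimes\cG_\beta\to\cG_\gamma$, the class $\alpha+\beta-\gamma$ is either zero or ample. In the latter case, it lies in $\Phi_+$, so $\gamma\le\alpha+\beta$ in both cases. The filtration is therefore multiplicative, and $\cG=\bigoplus\cG_\alpha$ is a sheaf of graded algebras. Fix a point $x_0$ of $\phi(S)$. By construction, $\cG(x_0)\simeq A$ as graded algebras.

If the least weight $\alpha$ were negative, $\cA_{\le\alpha}$ would have square zero, whereas $Y$ is reduced. Hence $\cA_{\le0}=\cG_0$. This bundle has no nonzero map to $E_f^*$, so it is $\cO_X$. Thus the maximal ideal of $A$ has only positive weights.

\medskip\noindent{\em Step 4: the filtration splits.}
On an affine open cover of $X$, choose splittings $s_i:\cG\to\cA$ of the filtered module $\cA$. Write $s_i^{-1}s_j=1+\eta_{ij}+\cdots$, where $\eta_{ij}$ lowers degrees by some $\delta>0$ and the other terms lower them further. Then $\eta$ is a cocycle with values in $\cEnd(\cG)_{-\delta}$, which is pure of class $\delta$. It is enough to show that $\eta$ is a coboundary: we can then modify the $s_i$ to increase $\delta$, and only finitely many $\delta$ occur.

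This is clear unless $\delta$ has index $1$. In that case, consider the map
$$\partial:\cEnd(\cG)_{-\delta}\to\cHom(\cG\otimes\cG,\cG)_{-\delta},\qquad(\partial\theta)(a,b)=\theta(a)b+a\theta(b)-\theta(ab).$$
Transport the product of $\cA$ to $\cG$ by $s_i$, and let $\mu_i$ be its component of degree $-\delta$. We have $\partial\eta_{ij}=\mu_j-\mu_i$, so $\partial\eta$ is a coboundary. The kernel of $\partial$ at $x_0$ consists of the derivations of $A$ of degree $-\delta$. It vanishes by Ma's theorem, applied to the grading given by an integral multiple of a rational approximation of $\lambda$. Hence $\partial$ is injective and its cokernel, being pure of class $\delta$, has no nonzero sections. So $H^1(\partial)$ is injective and $\eta$ is a coboundary.

We have proved $E_f\simeq\bigoplus_{\alpha>0}\cG_\alpha^*$. Since $E_f$ is ample, so are all nonzero weights.

\medskip\noindent{\em Step 5: variables and equations.}
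Let $\Pi$ be the monoid generated by the weights. Its nonzero elements are ample, and each has only finitely many predecessors. We consider $\cO_X$-algebras $\cR$ with an exhaustive increasing multiplicative filtration indexed by $\Pi$, such that $\cR_{\le0}=\cO_X$ and $\gr_\alpha\cR$ is pure of class $-\alpha$, together with a morphism $\cR\to\cA$ of filtered algebras.

Start with $\cR=\cO_X$. As long as $\gr\cR\to\cG$ is not bijective, let $\alpha>0$ be the least degree in which it fails to be so, and replace $\cR$ by an algebra $\cR'$ defined as follows.

\smallskip
(1) If $\gr_\alpha\cR\to\cG_\alpha$ is not injective, its kernel is pure and is isomorphic to the kernel of $\cR_{\le\alpha}\to\cA$. Choose a line subbundle $M^{-1}$ of class $-\alpha$ in the latter, and set $\cR'=\cR/M^{-1}\cR$.

(2) If it is injective, $\cR_{\le\alpha}$ is a subbundle of $\cA_{\le\alpha}$ with pure quotient. Choose a line subbundle $L^{-1}$ of class $-\alpha$ in this quotient. Two local lifts to $\cA_{\le\alpha}$ of generators of $L^{-1}$ are related by $x'=ux+g$, with $u\in\cO_X^\times$ and $g\in\cR_{\le\alpha}$. These formulas glue the polynomial rings $\cR[x]$, with $x$ of degree $\alpha$, into a filtered algebra $\cR'$ which maps to $\cA$.

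\smallskip
In case (2), the spectrum of $\cR'$ is an $L$-torsor over that of $\cR$. The bundle $\gr_\beta\cR'$ is a successive extension of the $\gr_{\beta-k\alpha}\cR\otimes L^{-k}$, hence is pure.

To deal with case (1), look at the fiber at $x_0$. By induction, the map $(\gr\cR)(x_0)\to A$ has the form
$$\C[x_1,\dots,x_a]/(F_1,\dots,F_b)\to A.$$
Each variable was chosen outside the subalgebra generated by the previous ones, which contained all elements of lower degree. So $x_1,\dots,x_a$ extend to a minimal system of homogeneous generators of $A$. Let $I$ be the ideal of relations among these generators, and let $F_{b+1}\in I$ be a relation given by $M^{-1}$. Each $F_j$ lies outside the ideal $(F_1,\dots,F_{j-1})$, which contains all elements of $I$ of lower degree. So $F_1,\dots,F_{b+1}$ are part of a minimal system of generators of $I$. As $A$ is a complete intersection, they form a regular sequence.

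The multiplication $\gr_\beta\cR\otimes M^{-1}\to\gr_{\beta+\alpha}\cR$ is therefore injective at $x_0$. Being a map between pure bundles of the same class, it is injective everywhere, with pure cokernel. It follows that this cokernel is $\gr_{\beta+\alpha}\cR'$, and that $\cR'$ defines a Cartier divisor in the spectrum of $\cR$, cut out by a section of $M$.

The same argument shows that each of the two operations is performed at most $e'$ times, where $e'\le e$ is the embedding dimension of $A$. The process thus ends with $\cR=\cA$, after exactly $e'$ operations of each kind. Every fiber of $\cA$ is then generated by $e'$ elements, so $e'=e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
Since $1\le e\le\log_2d$, Theorem \ref{main} applies and gives b). Let $\pi$ be the isogeny it provides. The bundle $E_f$ is a direct summand of $\pi_*\pi^*E_f=\bigoplus\pi_*\cG_\alpha^*$, and each $\pi^*\pi_*\cG_\alpha^*$ is pure. By the Krull--Schmidt theorem, the indecomposable summands of $E_f$ are semihomogeneous. This is a).

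To prove c), we may assume that $f$ is an iterated complete intersection, because the general case follows by taking invariants under the kernel of $\pi$. The cotangent complex ${\bf L}$ of $f$ is then a successive extension of the $f^*L_i^{-1}$ and the $f^*M_j^{-1}[1]$. For $k\ge1$, its derived exterior power $\bigwedge^k{\bf L}$ is therefore a successive extension of complexes $f^*N^{-1}[j]$, with $N$ an ample line bundle and $0\le j\le k$. By Kodaira vanishing, $H^q(Y,\bigwedge^k{\bf L})=0$ for $q+k<n$.

The cone of $f^*\Omega_X^p\to\Omega_Y^p$ is a successive extension of the $f^*\Omega_X^{p-k}\otimes\bigwedge^k{\bf L}$, for $1\le k\le p$, and $\Omega^1_X$ is trivial. Hence $H^q(Y,f^*\Omega_X^p)\to H^q(Y,\Omega_Y^p)$ is surjective for $p+q<n$. Its source is $H^q(X,\Omega_X^p)$, because $E_f^*$ is a successive extension of antiample line bundles. So $H^i(f,\C)$ is surjective for $i<n$. It is injective because $f$ is finite and surjective.
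\end{proof}

We end with some comments on the hypotheses and the conclusions.

\begin{rema}
Under the hypotheses of Theorem \ref{main}, $H^i(f,\Z)$ is bijective for $i\le n-e$. By the Cartan--Leray spectral sequence, it is enough to prove (\ref{K}) in this range after an isogeny. Partition the set $U_k$ of \S~\ref{s2} according to the first torsor in which the images of $y_1$ and $y_2$ differ. The $j$th piece is the nonvanishing locus of a section of an ample line bundle on a closed subset of $Y^k$ locally defined by $j-1$ equations. It has no compactly supported cohomology in degrees $\le n-j$, so (\ref{U}) holds for $i\le n-e$.
\end{rema}

\begin{rema}
Debarre constructs in \cite{de2} coverings of degree $n+1$ for which $Y$ is a smooth ample divisor in the product of $X$ with an elliptic curve. For $n\ge2$, they factor through no nontrivial isogeny, and $b_1(Y)>b_1(X)$. The bound in Theorem \ref{intro} must therefore be at least $d$. I do not know whether a bound linear in $d$ is enough.
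\end{rema}

\begin{rema}
The bundle $E_f$ need not be a direct sum of line bundles. Let $(X',\Theta)$ be a simple principally polarized abelian variety, let $\tau$ be the translation by a point of order $2$, and let $\pi:X'\to X$ be the quotient by $\tau$. Let $Y_1\to X'$ be a general double covering whose associated line bundle is $L=\cO_{X'}(3\Theta)$. The fiber product $Y_1\times_{X'}\tau^*Y_1$ descends to a covering $f$ of degree $4$ of $X$. Since $\tau^*L\not\simeq L$, the summand $\pi_*L$ of $E_f$ is simple of rank $2$.
\end{rema}

\begin{rema}
We have not shown that, after an isogeny, $Y$ is cut out by $e$ equations in a {\em direct sum} of $e$ line bundles. The torsors of Step 5 might be nontrivial, because $H^1(X,\cO_X)\ne0$.
\end{rema}

\begin{rema}
A class of index $1$ corresponds to a symmetric endomorphism with a simple eigenvalue, which generates a totally real field of degree $n$. Unless $X$ has real multiplication by such a field, our proofs are independent of \cite{ma}.
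\end{rema}

\backmatter
\end{document}
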